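\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Green}{\mathrm{G}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\LE}{\mathcal{E}}
\newcommand{\LM}{\mathcal{M}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\boldsymbol}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\So}{\Sigma^{\circ}}

\begin{document}

\title{Competitive erosion, competitive Hele-Shaw flow\\ and reduced Green's energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

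\begin{abstract}
Reduced Green's energy describes stationary states of the competitive Hele-Shaw flow, and also the level lines of the Gaussian free field with logarithmic singularities. We study the dynamics behind it. We define weak solutions of the flow for any number of droplets on a compact surface, and prove that they exist, are unique and contract in $L^1$. They are the scaling limit of competitive erosion with any number of colours and point sources. If no colour has half or more of the total injection rate, the flow and the lattice model both relax to maximizers of reduced Green's energy. The limit shapes are therefore conformally invariant, and their interfaces are trajectories of a quadratic differential. When the particles remember their homotopy class, the limit is the Strebel differential. This proves a weak form of a conjecture of Viklund and Witt Nystr\"om, for droplets with one source each on closed surfaces. For two colours we obtain, in the $L^1$ sense, Propp's prediction with point sources on the boundary.
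\end{abstract}

\tableofcontents

\section{Introduction}

Reduced Green's energy is a conformally covariant functional of an open set $D$ with marked points $\bs u=(u_1,\dots,u_M)$ and weights $\bs\gamma=(\gamma_1,\dots,\gamma_M)$:
\begin{equation}\label{eq:energy}
\LE_{\bs\gamma}(D;\bs u)=\sum_{i<k}\gamma_i\gamma_k\Green(D;u_i,u_k)+\sum_{j}\frac{\gamma_j^2}{2}\log\CR(D;u_j).
\end{equation}
Here $-\Delta\Green(D;u,\cdot)=2\pi\delta_u$, and $\log\CR(D;u)$ is the constant term in the expansion of $\Green(D;u,\cdot)$ at $u$. Viklund and Witt Nystr\"om~\cite{VN} introduced it to construct stationary solutions of the competitive Hele-Shaw flow, in which droplets fed by point sources push against each other. Liu, Lupu and Wu~\cite{LLW} then showed that its exponential is, up to an explicit factor, the density by which logarithmic singularities tilt the level lines of the Gaussian free field (GFF). Both results are static. The question that motivated the functional is dynamic: do competing droplets, deterministic or random, evolve towards the shapes that maximize it? In this article we show that they do.

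\paragraph*{Surfaces and colours.}
Let $\Sigma$ be a compact connected oriented surface of one of two kinds. In the \emph{flat case} it is a closed square-tiled surface, or the closure of a Lipschitz domain in one, with no cone point on $\partial\Sigma$. This includes all bounded Lipschitz domains of the plane. In the \emph{smooth case} it is any closed Riemannian surface. We write $\mathrm{d}A$ for area and $|\Sigma|$ for the total area. The boundary is reflecting.

Fix $M\ge1$ distinct points $u_1,\dots,u_M\in\Sigma$, which may lie on $\partial\Sigma$ but are not cone points, and weights $\gamma_\ell>0$ with $\sum_\ell\gamma_\ell=1$. Put $\So=\Sigma\setminus\{u_1,\dots,u_M\}$. A \emph{palette} is a covering $p:X\to\So$ with finitely many components, together with a lift $B_\ell\subset X$ of a punctured neighbourhood of each $u_\ell$. The centre $\tilde u_\ell$ of $B_\ell$ is the $\ell$-th \emph{source}. The \emph{weight} of a component of $X$ is the total weight of its sources. The points of $p^{-1}(x)$ are the colours available at $x$. There are two main examples.
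\begin{itemize}
\item \emph{The $n$-colour palette.} Here $X$ consists of $n$ copies of $\So$, and each source lies on one copy.
\item \emph{The droplet palette.} Here $\Sigma$ is closed and $X=\So\sqcup X_1\sqcup\dots\sqcup X_M$. The first component has no source and represents air. The component $X_\ell$ is the part over $\So$ of the universal cover of $\So\cup\{u_\ell\}$, and it carries the $\ell$-th source. A droplet that wraps around a handle or another source meets itself on a different sheet, and so it competes with itself, as in~\cite{VN}.
\end{itemize}
A \emph{colouring} is the indicator of a measurable subset of $X$ containing exactly one point of almost every fibre. It is \emph{degenerate} if it is the indicator of a one-sheeted component of positive weight.

\paragraph*{Competitive erosion.}
In the flat case, divide each unit square into squares of side $\delta$. The \emph{sites} are the squares that meet the interior of $\Sigma$, and two sites are adjacent if they share a side. This graph lifts to $X$, once $X$ is extended slightly beyond $\partial\Sigma$ and the graph is drawn so as to avoid the marked points. A state $\sigma$ consists of one lift of every site.

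The sources fire in an order $\ell_1,\ell_2,\dots$ which is either i.i.d.\ with law $\bs\gamma$ or periodic with frequencies $\bs\gamma$. At step $n$, a simple random walk on the lifted graph starts from a site of $B_{\ell_n}$ closest to the source, and runs until it reaches a site $Y_n\notin\sigma$. Then $Y_n$ replaces the element of $\sigma$ in its fibre. If the walk never leaves $\sigma$, nothing happens. Let $\chi^\delta_t$ be the indicator of the union of the squares in $\sigma$ after $\lfloor t\delta^{-2}\rfloor$ steps, ignoring the squares that touch a marked point.

With two colours firing alternately, this is Propp's competitive erosion~\cite{GLPP,GP}. Our conclusions are the following.
\begin{itemize}
\item The competitive Hele-Shaw flow has a well-posed weak formulation, and it is an $L^1$ contraction, see Theorem~\ref{thm:flow}.
\item Competitive erosion converges to this flow, see Theorem~\ref{thm:limit}.
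\item Both relax to maximizers of reduced Green's energy, see Theorem~\ref{thm:energy}.
\item For the droplet palette the limit is the Strebel differential, see Proposition~\ref{prop:strebel}. For two colours it is a level line of a sum of Green's functions, see Proposition~\ref{prop:two}.
\end{itemize}

\subsection{Competitive Hele-Shaw flow}

In the classical flow of~\cite{VN}, the pressure $v$ in a droplet is the Green potential of its sources. An interface moves with normal velocity $|\nabla v^+|-|\nabla v^-|$, where $v^\pm$ are the pressures on its two sides. Finding a useful notion of weak solution is posed as an open problem in~\cite[Section~1.2]{VN}. We propose the following one.

For a function $f$ on $X$, define
\[
\bar f(x)=\sum_{p(y)=x}f(y),\qquad \hat f=2f-\bar f\circ p,\qquad \la f,\varphi\ra=\int_X\nabla f\cdot\nabla\varphi .
\]
Thus $\hat f$ is the value of $f$ on a sheet minus its values on all other sheets. Take the sets $p(B_\ell)$ disjoint, and identify $B_\ell$ conformally with $\{0<|z|<3\}$, or with half of this set if $u_\ell\in\partial\Sigma$. Fix a smooth function $S$ on $X$ which is radial in each $B_\ell$ and vanishes outside the sets $\{|z|\le5/2\}$. On $\{|z|\le2\}\subset B_\ell$ we require $S=\frac{\gamma_\ell}{2\pi}\log\frac1{|z|}$, or twice this if $u_\ell\in\partial\Sigma$.

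A \emph{weak solution} on $[0,T)$ is a pair $(\chi,v)$ of nonnegative functions on $[0,T)\times X$ such that:
\begin{itemize}
\item[(W1)] $t\mapsto\chi_t$ is Lipschitz in $L^1(X)$, and $\bar\chi_t\le1$;
\item[(W2)] $v-S\in L^2((0,t);H^1(X))$ for all $t<T$, and $v(1-\chi)=0$ almost everywhere;
\item[(W3)] $\Delta v\ge0$ and $\partial_t\chi\ge\Delta\hat v$. That is, for every compactly supported $0\le\varphi\in H^1(X)$,
\begin{equation}\label{eq:weak}
\la v_t,\varphi\ra\le0\ \text{ for a.e. }t,\qquad \int_X(\chi_t-\chi_s)\varphi\ud A\ge-\int_s^t\la\hat v_r,\varphi\ra\ud r\ \text{ for }s<t.
\end{equation}
\end{itemize}
Test functions need not vanish over $\partial\Sigma$.

To see where (W3) comes from, lift a piecewise smooth classical solution to $X$, and suppose that the two sides of each interface arc lie on different sheets. On these two sheets the transport formula gives $\partial_t\chi=\pm(|\nabla v^+|-|\nabla v^-|)\ud s=\Delta\hat v$. On every other sheet $\partial_t\chi=0\ge\Delta\hat v$. Such classical solutions are therefore weak solutions.

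We will often assume that no colour dominates:
\begin{equation}\label{eq:H}
\text{every one-sheeted component of $X$ has weight less than }1/2.
\end{equation}

\begin{theorem}\label{thm:flow}
Fix a surface and a palette as above.
\begin{enumerate}
\item[(1)] For every non-degenerate colouring $\chi_0$ there are $T_*\in(0,\infty]$ and a weak solution on $[0,T_*)$ starting from $\chi_0$. If $T_*<\infty$, then $\chi_t$ tends to a degenerate colouring as $t\uparrow T_*$.
\item[(2)] If two weak solutions $(\chi,v)$ and $(\chi',v')$ start from colourings, then $\chi_t$ and $\chi'_t$ are colourings for all $t$, and $\|\chi_t-\chi'_t\|_{L^1(X)}$ is non-increasing. In particular $\chi_0$ determines $\chi_t$.
\item[(3)] Under~\eqref{eq:H}, we have $T_*=\infty$.
\end{enumerate}
\end{theorem}

With two colours, (W3) reduces to a scalar equation of Stefan type, whose theory is classical. With three colours, or with one droplet that meets itself, there is no such equation, and (W3) does not say which colour is eroded. The point of Theorem~\ref{thm:flow} is that the inequalities still determine the motion.

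We prove part~(2) in Section~\ref{sec:contraction} by doubling the variables, a method due to Kru\v{z}kov~\cite{Kru} and extended to degenerate second-order equations by Carrillo~\cite{Car}. The time-independent form of (W3) is the system of inequalities of Conti, Terracini and Verzini~\cite{CTV} for segregated populations. See~\cite{WZ} for uniqueness results for such populations, and~\cite{GL} for the one-phase flow on covering surfaces.

\subsection{Scaling limit}

\begin{theorem}\label{thm:limit}
Assume the flat case. Suppose that $\chi_0^\delta$ converges in $L^1(X)$ to a non-degenerate colouring $\chi_0$, and let $\chi$ be the solution in Theorem~\ref{thm:flow}. Then, for every $T<T_*$,
\[
\sup_{t\le T}\|\chi^\delta_t-\chi_t\|_{L^1(X)}\longrightarrow0\qquad\text{in probability as }\delta\to0.
\]
\end{theorem}

For one colour invading air, the chain is internal DLA, whose scaling limit is known~\cite{GQ,LP}. We prove Theorem~\ref{thm:limit} and Theorem~\ref{thm:flow}(1) together in Section~\ref{sec:limit}. The inequalities in (W3) are linear, so they pass to weak limits. The contraction then shows that the colours do not mix, as in DiPerna's treatment of measure-valued solutions~\cite{DiP}. No estimate on the roughness of the discrete interface is needed.

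\subsection{Reduced Green's energy}

A \emph{configuration} is an open subset $D$ of $X\cup\{\tilde u_1,\dots,\tilde u_M\}$ which contains the sources, on which $p$ is injective, and for which $\Sigma\setminus p(D)$ is not polar. For the $n$-colour palette, it is a family of $n$ disjoint open sets, each containing the sources of its colour. Its energy is $\LE_{\bs\gamma}(p(D);\bs u)$, with the Neumann condition on $\partial\Sigma$. Its pressure $v_D$ is the lift to $D$ of $\frac1{2\pi}\sum_\ell\gamma_\ell\Green(p(D);u_\ell,\cdot)$, extended by zero.

Let $\LM\subset L^1(X)$ be the set of indicators of the configurations of maximal energy. A change of charts adds a constant to the energy, so $\LM$ is conformally invariant. We write $\Green_\Sigma$ for the Green's function of the whole surface, with Neumann condition and zero mean.

\begin{theorem}\label{thm:energy}
Assume~\eqref{eq:H}.
\begin{enumerate}
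\item[(1)] The set $\LM$ is non-empty and consists of colourings that are fixed by the flow. For a maximizer $D$, the differential $(\partial_z\bar v_D)^2\mathrm{d}z^2$ extends to a holomorphic quadratic differential on $\So$, with double poles at the marked points. The interface $\{\bar v_D=0\}$ is a union of its vertical trajectories and zeros.
\item[(2)] The set $\LM$ has a single element, unless there are signs with $\sum_\ell\pm\gamma_\ell=0$ such that the interface of a maximizer is a level set of $\sum_\ell\pm\gamma_\ell\Green_\Sigma(u_\ell,\cdot)$.
\item[(3)] Every solution in Theorem~\ref{thm:flow}(1) converges in $L^1(X)$ to an element of $\LM$ as $t\to\infty$.
\item[(4)] In the flat case, for every $\eps>0$ there is $T<\infty$ such that
\begin{equation}\label{eq:relax}
\lim_{\delta\to0}\ \sup_{\chi^\delta_0}\ \sup_{t\ge T}\ \PP\big[\dist_{L^1}(\chi^\delta_t,\LM)>\eps\big]=0.
\end{equation}
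In particular, every stationary law of competitive erosion concentrates on $\LM$.
\end{enumerate}
\end{theorem}

For example, three colours with one source each and equal rates have a deterministic, conformally invariant limit shape. It is reached in $O(\delta^{-2})$ steps from any initial state. The limit shape theorems of Ganguly, Levine, Peres and Propp~\cite{GLPP} and of Ganguly and Peres~\cite{GP} concern two colours. The problem of more colours is raised in~\cite[Section~2]{GP}, where it is noted that there was no conjecture for the interfaces. The concrete rule suggested there conserves the area of each colour. Our theorem treats prescribed rates, as in~\cite{VN}, and does not cover that rule.

We prove Theorem~\ref{thm:energy} in Section~\ref{sec:asymptotic}. The key is Lemma~\ref{lem:lyapunov}, which extends the two-colour Lyapunov function of~\cite{GLPP,GP}. Part~(1) is close to the existence theorem of~\cite{VN}, and its proof uses known variational arguments~\cite{CTV,Wolf}.

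\subsection{Consequences: Strebel differentials}

Let $\Sigma$ be closed, with $M\ge3$ if it is a sphere. Strebel's theorem~\cite[Theorem~23.5]{Str} provides a holomorphic quadratic differential on $\So$ with the following properties. Its zeros and critical vertical trajectories form a finite graph, all of whose vertices have degree at least three. The complement of the graph consists of $M$ simply connected domains $D_\ell\ni u_\ell$. In $D_\ell$ the differential equals $(2\gamma_\ell\,\partial_z\Green(D_\ell;u_\ell,z))^2\mathrm{d}z^2$.

\begin{proposition}\label{prop:strebel}
For the droplet palette on such a surface, with arbitrary weights, condition~\eqref{eq:H} holds. The only element of $\LM$ is the lift of the Strebel partition $(D_1,\dots,D_M)$. Hence from every colouring the flow exists for all times, is unique, and converges to the Strebel partition. In the flat case, competitive erosion converges to it in the sense of~\eqref{eq:relax}.
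\end{proposition}

Global existence, uniqueness and convergence to a stationary solution form~\cite[Conjecture~1]{VN}. Proposition~\ref{prop:strebel} proves these three statements for weak solutions, on closed surfaces, with one source per droplet. We do not prove that the moving interfaces are piecewise smooth.

Our flow differs from that of~\cite{VN} when the two sides of an interface lie on the same sheet, for instance when a droplet closes around a pocket containing no source. In~\cite{VN} such a wall is kept until it becomes a slit, whereas here it disappears at once. For the same reason, our lattice model is not the interface erosion of~\cite{VN}.

\subsection{Consequences: level lines}

\begin{proposition}\label{prop:two}
Consider the two-colour palette in which blue and red both have weight $1/2$. Let $h=\sum_\ell\pm\gamma_\ell\Green_\Sigma(u_\ell,\cdot)$, with the sign $+$ for blue sources. For $0<\alpha<|\Sigma|$, let $\chi^{(\alpha)}$ be the colouring whose blue region is the set $\{h>c\}$ of area $\alpha$. Then the flow from any colouring of blue area $\alpha$ exists for all times and converges to $\chi^{(\alpha)}$. In the flat case with periodic firing, \eqref{eq:relax} holds with $\{\chi^{(\alpha)}\}$ in place of $\LM$, for initial states whose blue area tends to $\alpha$.
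\end{proposition}

Propp predicted this limit shape for a simply connected domain with two point sources on the boundary. Ganguly and Peres~\cite{GP} proved it for analytic boundaries, with the sources spread over small interior discs, and left point sources open. Proposition~\ref{prop:two} settles that case in $L^1$, for Lipschitz domains of any topology. The result of~\cite{GP} holds in the stronger Hausdorff sense and with exponential bounds, which we do not obtain. Remark~\ref{rem:gff} shows that the GFF level lines of~\cite{LLW} concentrate on interfaces of this kind when the singularities are large.

\paragraph*{Outline.}
Section~\ref{sec:pre} collects notation and a Poincar\'e inequality. Section~\ref{sec:contraction} proves the contraction. Section~\ref{sec:limit} proves the scaling limit and the existence of the flow. Section~\ref{sec:asymptotic} proves Theorem~\ref{thm:flow}(3), Theorem~\ref{thm:energy} and the two propositions.

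\section{Preliminaries}\label{sec:pre}

\subsection{Segregated functions}

\paragraph*{Boundary points.}
Near a point of $\partial\Sigma$ we use a conformal chart onto a half-disc and extend all functions evenly. This turns inequalities with the Neumann condition into inequalities in a disc, and a source of weight $\gamma$ into an interior source of weight $2\gamma$. Area becomes $A(z)\ud z$ with $A\in L^1$, and the local arguments below use nothing more about $A$. We therefore write local computations at interior points only.

\paragraph*{Sheets.}
Over a small disc in $\So$, a function $f$ on $X$ is a countable family $(f_i)$ indexed by the sheets. We call $f\ge0$ \emph{segregated} if $f_if_j=0$ almost everywhere for $i\ne j$. The gradient of a Sobolev function vanishes almost everywhere on its zero set. Hence a segregated function of finite energy satisfies
\begin{equation}\label{eq:grad}
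|\nabla\bar f|^2=|\nabla\hat f_i|^2=\sum_j|\nabla f_j|^2 .
\end{equation}

We call $v$ \emph{admissible} if it is segregated and $v-S\in H^1(X)$. In a weak solution, $v_t$ is admissible for almost every $t$. For segregated $v$ and $v'$, put
\[
d(v,v')=\sum_i|v_i-v'_i|=\bar v+\bar v'-2\sum_i\min(v_i,v_i').
\]
At most two sheets contribute at each point. So $d(v,v')\in H^1(\Sigma)$ for admissible $v$ and $v'$, and likewise $\bar v-\bar S\in H^1(\Sigma)$. Since $d(v,v')=\pm\bar v\pm\bar v'$ at each point,
\begin{equation}\label{eq:triangle}
\big||\nabla\bar v|-|\nabla\bar v'|\big|\le|\nabla d(v,v')|\quad\text{almost everywhere.}
\end{equation}

By a partition of unity and summation over the sheets, \eqref{eq:weak} also holds for every segregated $\varphi\in H^1(X)$ that vanishes over a neighbourhood of the marked points. We call an admissible $V$ \emph{stationary} if $\Delta V\ge0\ge\Delta\hat V$. In that case $(\one\{V>0\},V)$ is a time-independent weak solution.

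\paragraph*{Cutoffs.}
Let $\zeta_n$ be the function on $\Sigma$ which, in the chart at each $u_\ell$, vanishes for $|z|\le e^{-2n}$ and is affine in $\log|z|$ for $e^{-2n}\le|z|\le e^{-n}$, and which equals $1$ elsewhere. We also regard it as a function on $X$. We have $|\nabla\zeta_n|\le2/(|z|\log\frac1{|z|})$, so the two-dimensional Hardy inequality gives
\begin{equation}\label{eq:hardy}
\|f\nabla\zeta_n\|_2\le C\|f\|_{H^1(\Sigma)}\quad\text{and}\quad\|f\nabla\zeta_n\|_2\to0\qquad\text{for }f\in H^1(\Sigma).
\end{equation}
For admissible $v$, a direct computation for $S$ and Cauchy--Schwarz for $v-S$ give
\begin{equation}\label{eq:flux}
-\int_{B_\ell}\nabla v\cdot\nabla\zeta_n\to\gamma_\ell,\qquad\int_{X\setminus\bigcup_\ell B_\ell}|\nabla v||\nabla\zeta_n|\to0.
\end{equation}

We will also use the following \emph{Liouville property}: a bounded subharmonic function $0\le e\in H^1_{\mathrm{loc}}(\So)$ is constant. Indeed, testing with $\zeta_n^2e$ gives $\|\zeta_n\nabla e\|_2\le2\|e\nabla\zeta_n\|_2\to0$.

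\subsection{Poincar\'e inequality}

We write $|Df|$ for the total variation measure of $f$.

\begin{lemma}\label{lem:poincare}
Let $X'$ be a component of $X$, let $K\subset\So$ be compact, and let $\eps>0$. There are a compact set $K'\subset\So$ and $C<\infty$ such that
\[
\|f\|_{L^1(p^{-1}K)}\le C\,|Df|(p^{-1}K')
\]
for every segregated $f$ supported in $X'$. If $X'$ is one-sheeted, we require that $f$ vanishes on a subset of $X'$ of area at least $\eps$.
\end{lemma}

\begin{proof}
Let $K'\supset K$ be a Lipschitz subsurface obtained by removing small discs around the marked points, of total area less than $\eps/2$. In the one-sheeted case the claim is the usual Poincar\'e inequality on $K'$.

In the other case, suppose that $\|f_n\|_{L^1(p^{-1}K')}=1$ and $|Df_n|(p^{-1}K')\to0$. Then $\bar f_n$ tends in $L^1(K')$ to a constant $c>0$. Cover $K'$ by finitely many simply connected Lipschitz subdomains $U$ with connected pairwise intersections. On all sheets over $U$ except at most one, $f_n$ vanishes on half of $U$. By the Poincar\'e inequality on $U$, the total $L^1$ norm on those sheets tends to zero. On the remaining sheet, $f_n-c\to0$ in $L^1$.

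For large $n$ these remaining sheets must agree on the overlaps. They define a continuous section of $X'$ over $K'$. This is impossible, because the part of $X'$ over $K'$ is connected and has several sheets.
\end{proof}

\section{Contraction}\label{sec:contraction}

We first prove the contraction on the lattice, where it is elementary. We then prove its continuum counterpart directly from (W1)--(W3).

\subsection{Coupling on the lattice}

\begin{lemma}\label{lem:coupling}
Drive two copies of competitive erosion by the same sources and the same walks. Then the number of sites at which they differ is non-increasing.
\end{lemma}

\begin{proof}
If the walk leaves $\sigma$ and $\sigma'$ at the same time, the same lifted site is added to both. Suppose it leaves $\sigma$ first, at $Y$. Then $Y\in\sigma'\setminus\sigma$, so adding $Y$ to $\sigma$ removes one discrepancy. The update of $\sigma'$ creates at most one.
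\end{proof}

\subsection{Doubling of variables and proof of Theorem~\ref{thm:flow}(2)}

Let $B\subset\mathbb R^2$ be a disc, and write $\mathcal D=\Delta_x+\Delta_y+2\nabla_x\cdot\nabla_y$ on $B\times B$.

\begin{lemma}\label{lem:kato}
Let $f,g\in H^1(B)$ be nonnegative and subharmonic, and let $0\le\psi\in C_c^\infty(B\times B)$. Then
\[
\iint\min(f(x),g(y))\,\mathcal D\psi\le\iint\Big(\one\{g(y)>0\}f(x)\Delta_x\psi+\one\{f(x)>0\}g(y)\Delta_y\psi\Big).
\]
\end{lemma}

\begin{proof}
Let $m(a,b)=\frac12\big(a+b-\sqrt{(a-b)^2+\eps^2}\big)$. Then $|m-\min|\le\eps$ and $0\le m_a,m_b\le1$. Moreover $m_{aa}=m_{bb}=-m_{ab}=-\kappa$, where $\kappa\ge0$ is bounded. We evaluate these functions at $(f(x),g(y))$.

For fixed $y$, integration by parts gives
\[
\int m\,\Delta_x\psi\ud x=-\int\nabla f\cdot\nabla_x(m_a\psi)\ud x-\int\kappa|\nabla f|^2\psi\ud x\le\int f\Delta_x\psi\ud x-\int\kappa|\nabla f|^2\psi\ud x,
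\]
where we tested the subharmonicity of $f$ with $(1-m_a)\psi$. We use this bound when $g(y)>0$. When $g(y)=0$, we have $|m|\le\eps$, so the left side is $O(\eps)$. The term $\Delta_y\psi$ is treated in the same way. The mixed term equals $2\iint\kappa\,\nabla f\cdot\nabla g\,\psi$.

Hence $\iint m\,\mathcal D\psi$ is at most the right side of the lemma, plus $O(\eps)$, minus
\[
\iint\kappa\psi\Big(\one\{g>0\}|\nabla f|^2+\one\{f>0\}|\nabla g|^2-2\nabla f\cdot\nabla g\Big).
\]
The last bracket equals $\one\{f>0,g>0\}|\nabla f-\nabla g|^2\ge0$ almost everywhere. Let $\eps\to0$.
\end{proof}

\begin{proposition}\label{prop:overlap}
For any two weak solutions on $[0,T)$, the overlap $\int_X\chi_t\chi'_t\ud A$ is non-decreasing in $t$.
\end{proposition}

\begin{proof}
Work over a coordinate disc $B$ with closure in $\So$. Evaluate $(\chi,v)$ at $(t,x)$ and $(\chi',v')$ at $(s,y)$. Take $0\le\eta\in C_c^\infty((0,T)^2)$, a function $\psi$ as in Lemma~\ref{lem:kato}, and a finite set $F$ of sheets. Test the inequality for $\chi_i$ with $\eta\psi\chi_i'$ and integrate over $(s,y)$. Do the same with the two solutions exchanged, and sum over $i\in F$. This gives
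\begin{equation}\label{eq:double}
-\int\big(A(x)\partial_t\eta+A(y)\partial_s\eta\big)\psi\sum_{i\in F}\chi_i\chi_i'\ge\int\eta\sum_{i\in F}\Big(\chi_i'(2v_i-\bar v)\Delta_x\psi+\chi_i(2v_i'-\bar v')\Delta_y\psi\Big).
\end{equation}

By subharmonicity, $\int v_i\Delta_x\psi\ud x$ and $\int\bar v\Delta_x\psi\ud x$ are nonnegative. We also have $\chi_i'\ge\one\{v_i'>0\}$ and $\sum_i\chi_i'\le1$. The same facts hold with the solutions exchanged. By Lemma~\ref{lem:kato}, the right side of~\eqref{eq:double} is at least
\[
\int\eta\Big(2\sum_{i\in F}\min(v_i,v_i')\,\mathcal D\psi-\bar v\Delta_x\psi-\bar v'\Delta_y\psi\Big)=\int\eta\Big(2\sum_{i\in F}\min(v_i,v_i')-\bar v-\bar v'\Big)\mathcal D\psi .
\]
The equality holds because $\bar v$ does not depend on $y$ and $\bar v'$ does not depend on $x$. As $F$ exhausts the sheets, the last bracket tends to $-\sum_i|v_i(t,x)-v_i'(s,y)|$.

Choose $\psi=\varphi(x)\rho_\eps(x-y)$ and $\eta=\theta(t)\rho_\tau(t-s)$, with standard mollifiers and $\varphi,\theta\ge0$. Then $\mathcal D\psi=\rho_\eps\Delta\varphi$ and $(\partial_t+\partial_s)\eta=\theta'\rho_\tau$. Let first $\eps\to0$ and then $\tau\to0$. Continuity of translations in $L^1$ and dominated convergence give
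\[
-\iint\theta'\varphi\sum_i\chi_i\chi_i'\ud A\ud t\ge\iint\theta\,\nabla d(v_t,v_t')\cdot\nabla\varphi .
\]

By a partition of unity and approximation, this holds for $\varphi=\zeta_n$. Since $\nabla d(v,v')$ is square integrable on $\operatorname{supp}\theta\times\Sigma$, the right side tends to zero as $n\to\infty$. So the overlap has a nonnegative derivative in the sense of distributions. It is continuous by (W1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}(2)]
Taking $\chi'=\chi$ gives $\int\chi_t^2\ud A\ge|\Sigma|$. Since $\bar\chi_t\le1$, this forces $\chi_t$ to be a colouring. For colourings, $\|\chi_t-\chi_t'\|_{L^1}=2|\Sigma|-2\int\chi_t\chi_t'\ud A$.
\end{proof}

\section{Scaling limit}\label{sec:limit}

We estimate the Green's function of a single walk in Section~\ref{subsec:green}. In Section~\ref{subsec:limit} we show that all limit points of the chain are weak solutions. We assume the flat case until the last proof of the section.

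\subsection{Green's function of one walk}\label{subsec:green}

Let $\la f,\psi\ra_\delta$ be the sum of $(f(x)-f(y))(\psi(x)-\psi(y))$ over the edges of the lifted graph. Consider a walk that starts from a site $o$ at a source and is stopped at its first site $Y\notin\sigma$. Let $g(x)$ be its expected number of visits to $x\in\sigma$ before it stops, divided by the degree of $x$. Put $g=0$ off $\sigma$. Then
\begin{equation}\label{eq:dynkin}
\E[\psi(Y)]=\psi(o)-\la g,\psi\ra_\delta\qquad\text{for every function }\psi.
\end{equation}
We regard $g$ as a segregated function on $X$ that is constant on squares.

\begin{lemma}\label{lem:green}
Fix $\eps>0$ and a neighbourhood $U\subset\bigcup_\ell B_\ell$ of the sources. There is $C<\infty$ such that the following holds for all small $\delta$. Suppose that $\sigma$ covers an area at most $|\Sigma|-\eps$ of each one-sheeted component of positive weight. Then the walk leaves $\sigma$ almost surely, $g\le C$ outside $U$, and $\la g\wedge k,g\wedge k\ra_\delta\le k$ for all $k>0$.
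\end{lemma}

\begin{proof}
If the walk could not leave $\sigma$, the indicator of the sites it can reach would have zero variation, contradicting Lemma~\ref{lem:poincare}. By~\eqref{eq:dynkin},
\[
\la g\wedge k,g\wedge k\ra_\delta\le\la g,g\wedge k\ra_\delta\le k.
\]
Let $f=g\wedge k$, and let $W$ be $\delta$ times the sum of $|f(x)-f(y)|$ over all edges. Only $O(\delta^{-2})$ edges meet $\sigma$, so $W\le C\sqrt k$. The total variation of $f$ is at most $W$. By Lemma~\ref{lem:poincare}, the $L^1$ norm of $f$ over any fixed compact subset of $\So$ is $O(\sqrt k)$.

Now take $k=g(x)>0$ with $x\notin U$. By the maximum principle, there is a lattice path from $x$ to $o$ on which $f=k$. Take a bi-Lipschitz chart from a neighbourhood of the source in $U$ onto a disc or half-disc. In a fixed annulus, draw concentric circles whose spacing is a large multiple of $\delta$. The sites near these circles form at least $c/\delta$ disjoint connected sets. Each set contains at least $c/\delta$ full squares, and the path meets each of them.

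On each set, $k$ is at most the average of $f$ over the full squares plus the sum of $|f(x)-f(y)|$ over the edges. Summing over the sets and multiplying by $\delta$ gives $k\le C\sqrt k$.
\end{proof}

\subsection{Limit points and proof of Theorem~\ref{thm:limit}}\label{subsec:limit}

We have $\|\chi_t^\delta-\chi_s^\delta\|_{L^1}\le2|t-s|+2\delta^2$. So every sequence of trajectories with $\delta\to0$ has a subsequence along which $\chi_t^\delta$ converges weakly-$*$ in $L^\infty(X)$ for every $t$. Any such limit point $\chi$ satisfies (W1). Let $T(\chi)$ be the first time at which $\chi_t$ is a degenerate colouring.

\begin{proposition}\label{prop:limitpoints}
Take a sequence $\delta\to0$ with arbitrary initial states, and realize the chains on one probability space. There is a deterministic subsequence along which, almost surely, every limit point $\chi$ is the first component of a weak solution on $[0,T(\chi))$.
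\end{proposition}

\begin{proof}
We use smooth test functions $\varphi\ge0$ with compact support in $X\cup\{\tilde u_1,\dots,\tilde u_M\}$ that are constant near each source and vanish near the cone points. The site replaced by $Y_n$ is another point of the fibre of $Y_n$. Hence step $n$ changes $\delta^2\sum_{x\in\sigma}\varphi(x)$ by at least $\delta^2\hat\varphi(Y_n)$.

The martingale
\[
\delta^2\sum_{n\le t\delta^{-2}}\big(\hat\varphi(Y_n)-\E[\hat\varphi(Y_n)\mid\ell_n\text{ and the past}]\big),
\]
in which walks that never stop are omitted, has variance $O(\delta^2)$ for bounded $t$. Along a deterministic subsequence it tends to zero locally uniformly, almost surely, for all $\varphi$ in a countable dense family. We may also assume that the firing frequencies converge to $\bs\gamma$ on every time interval. The rest of the argument is deterministic.

Fix a limit point $\chi$ and $T<T(\chi)$. The area covered on a one-sheeted component converges uniformly on $[0,T]$, so Lemma~\ref{lem:green} applies to all steps up to time $T$. Let $g_n$ be the Green's function of step $n$, and put $v^\delta_t=g_n$ for $(n-1)\delta^2\le t<n\delta^2$.

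By a diagonal extraction, $v^\delta$ and $\bar v^\delta$ converge weakly in space-time, away from the sources, to functions $v$ and $q$. This can be done for all $T<T(\chi)$ at once. By Lemma~\ref{lem:green}, the supremum and the Dirichlet energy of $v_t$ outside any neighbourhood $U$ of the sources are bounded, uniformly in $t\le T$. The same holds for $q_t$ outside $p(U)$.

\medbreak\noindent
\emph{Step 1: $v(1-\chi)=0$.} Let $\varphi$ be supported in an interior disc on one sheet. There $v^\delta_t$ has bounded variation, uniformly in $\delta$ and $t$. Since $v^\delta(1-\chi^\delta)=0$, a spatial mollification gives
\[
\iint\varphi(1-\chi^\delta)(v^\delta*\rho_\eps)=O(\eps).
\]
The left side equals $\iint v^\delta\,\big(\varphi(1-\chi^\delta)\big)*\rho_\eps$, in which the second factor converges pointwise and boundedly. Let $\delta\to0$ and then $\eps\to0$. In particular, $v$ is segregated.

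\medbreak\noindent
\emph{Step 2: $\nabla q=\nabla\bar v$.} Work over a disc in $\So$, and let $F$ be a finite set of sheets. By~\eqref{eq:dynkin}, the sum of $g_n$ over the sheets outside $F$ is discrete subharmonic. Hence $q_t-\sum_{i\in F}v_{t,i}$ is nonnegative and subharmonic. Letting $F$ grow, so is $e_t=q_t-\bar v_t$. Near $u_\ell$, the function $e_t$ is at most the limit of the sum of $v^\delta$ over the sheets other than $B_\ell$, which is bounded. By the Liouville property, $e_t$ is constant.

\medbreak\noindent
\emph{Step 3: the inequalities.} On the support of $\nabla\varphi$, the discrete gradients of $v^\delta$ are bounded in $L^2$ and converge weakly in the interior. The edges within distance $\eps$ of the boundary contribute $O(\sqrt\eps)$ to $\la v^\delta,\varphi\ra_\delta$. The same holds for $\bar v^\delta$ and $\bar\varphi$. Passing to the limit in~\eqref{eq:dynkin} with $\psi=\varphi$ and $\psi=\hat\varphi$, and using Step~2, we obtain
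\begin{align}
\la v_t,\varphi\ra&\le\sum_\ell\gamma_\ell\varphi(\tilde u_\ell)\quad\text{for a.e. }t,\label{eq:lim1}\\
\int(\chi_t-\chi_s)\varphi\ud A&\ge\int_s^t\Big(\sum_\ell\gamma_\ell\hat\varphi(\tilde u_\ell)-\la\hat v_r,\varphi\ra\Big)\ud r.\label{eq:lim2}
\end{align}
Points have zero capacity. By density, these inequalities therefore hold for all compactly supported $0\le\varphi\in H^1$ that are constant near the sources. This contains (W3).

\medbreak\noindent
\emph{Step 4: finite energy at the sources.} Work in $B_\ell$. Write $L=\frac1{2\pi}\log\frac1{|z|}$ and $w=v-\gamma_\ell L$. Let $b=\bar v-v$ be the sum over the other sheets, so that $0\le b\le C$.

Radial test functions in~\eqref{eq:lim1} show that the mean of $v_t$ on the circle $\{|z|=r\}$ has slope at most $\gamma_\ell/2\pi$ as a function of $\log(1/r)$. Since $v_t$ is nonnegative and subharmonic, it is $O(\log\frac1{|z|})$. The bound on the slope then shows that $w_t$ extends to a subharmonic function on $\{|z|<2\}$. It is uniformly bounded on $\{1/2\le|z|<2\}$.

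In the unit disc, the Riesz decomposition gives $w_t=H_t-P_t$. Here $H_t$ is harmonic with $|H_t|\le C$, and $P_t$ is the Green potential of the measure $\omega_t=\Delta w_t$, whose mass is at most $C$. Since $v\ge0$, we have $P_t\le C+\gamma_\ell L$. Therefore
\begin{equation}\label{eq:potential}
\int|\nabla P_t|^2=\int P_t\ud\omega_t\le C+\gamma_\ell\int L^+\ud\omega_t .
\end{equation}

Take $\varphi=\min(L^+,k)$ in~\eqref{eq:lim2}. The integrand on the right equals $\int\varphi\ud\omega_r+\int\nabla b_r\cdot\nabla\varphi$. The last integral is the difference of two circle means of $b_r$, so it is bounded. Letting $k\to\infty$,
\[
\int_0^T\!\!\int L^+\ud\omega_t\ud t\le\int L^+\ud A+CT<\infty.
\]
With~\eqref{eq:potential}, this shows that $v-S\in L^2((0,T);H^1(X))$, and (W2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit} and Theorem~\ref{thm:flow}(1)]
In the flat case, every colouring is an $L^1$ limit of lattice states. Proposition~\ref{prop:limitpoints} then gives a weak solution from $\chi_0$ on $[0,T(\chi))$, and $T(\chi)>0$ by continuity. By Theorem~\ref{thm:flow}(2), two limit points agree until one of them degenerates. So they all have the same degeneration time $T_*$ and agree before it.

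Thus $\chi_t^\delta\to\chi_t$ weakly for $t<T_*$, almost surely along the subsequence. As $\chi_t$ is a colouring, $\int\chi_t^\delta\chi_t\ud A\to|\Sigma|$, which gives convergence in $L^1$. Equicontinuity makes it uniform on $[0,T]$. Every sequence $\delta\to0$ has such a subsequence, so the convergence holds in probability.

In the smooth case we only need existence, and we run the same argument for a Brownian version of the chain. Take smooth triangulations with mesh tending to zero, with the marked points among the vertices. Let $\delta^2$ be the smallest area of a triangle. A state selects one lift of each triangle. A Brownian motion starts from a source and stops at the first point $Y$ that lies in the closure of an unselected lifted triangle. One such triangle is chosen, and it becomes selected with probability $\delta^2$ divided by its area.

The conditional mean of the change of $\int\varphi\chi^\delta\ud A$ in one step is then at least $\delta^2(\E[\hat\varphi(Y)]-o(1))$. The variance of the associated martingale is at most a constant times the largest area of a triangle. Let $g$ be the Green's function of the stopped motion. It satisfies~\eqref{eq:dynkin} with $\la\cdot,\cdot\ra$ in place of $\la\cdot,\cdot\ra_\delta$, and $\la g\wedge k,g\wedge k\ra\le k$. Lemma~\ref{lem:green} holds with the same proof, on integrating over the radii of the circles. The proof of Proposition~\ref{prop:limitpoints} uses nothing else about the chain.
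\end{proof}

\section{Asymptotics}\label{sec:asymptotic}

We construct the maximizers in Section~\ref{subsec:max} and the Lyapunov function in Section~\ref{subsec:lyapunov}. We prove Theorem~\ref{thm:energy} in Section~\ref{subsec:convergence}, and the two propositions in Section~\ref{subsec:consequences}.

\subsection{Maximizers of reduced Green's energy}\label{subsec:max}

For admissible $v$, define
\[
J(v)=\int_X|\nabla(v-S)|^2-2\int_X(v-S)\Delta S .
\]
Here $\Delta S$ is computed pointwise on $X$. It is smooth, has compact support, and has integral $\gamma_\ell$ over $B_\ell$. A change of $v$ over a compact subset of $\So$ changes $J$ by the same amount as the Dirichlet energy over that set.

\begin{lemma}\label{lem:existence}
Under~\eqref{eq:H}, the functional $J$ has a minimizer.
\end{lemma}

\begin{proof}
Let $v$ be admissible, and put $w=v-S$ and $N=\|\nabla w\|_2$. Call a component \emph{large} if it is one-sheeted and $v>0$ on more than half of it. There is at most one large component. If $B_\ell$ lies in a component that is not large, Lemma~\ref{lem:poincare} gives $\|w\|_{H^1(B_\ell)}\le C(1+N)$. So if no component is large, then $J(v)\ge N^2-C(1+N)$.

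Suppose that $X_1$ is large. Let $a<1/2$ be its weight, and let $m$ be the mean of $v$ on $X_1$. The Poincar\'e inequality gives $\|w-m\|_{H^1(X_1)}\le C(1+N)$, and hence
\begin{equation}\label{eq:coercive}
J(v)\ge N^2-2am-C(1+N).
\end{equation}

Take a source $\tilde u_\ell$ that is not on $X_1$. Write $z=e^{-s+i\theta}$ with $s\ge0$, and $\beta=\gamma_\ell/2\pi$. Let $v_1$ and $v_2$ be the values of $v$ on $X_1$ and on $B_\ell$. For almost every $\theta$, the function $\partial_sv_2-\beta$ is square integrable in $s$. So $v_2\to\infty$, and $v_1=0$ for large $s$. Where $v_1>0$, we have $\partial_sv_2=0$. Therefore
\[
\int_0^\infty\big(|\partial_sv_1|^2+|\partial_sv_2-\beta|^2\big)\ud s\ge2\beta\int_0^\infty|\partial_sv_1|\ud s\ge2\beta\,v_1(e^{i\theta}).
\]
Integrate over $\theta$ and sum over these sources. This gives $N^2\ge2(1-a)m-C(1+N)$. With~\eqref{eq:coercive}, we get $J(v)\ge\frac{1-2a}{1-a}N^2-C(1+N)$.

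Along a minimizing sequence, $N$ and $m$ are thus bounded. By the Poincar\'e inequality for $\bar v-\bar S$ on $\Sigma$, the functions $w$ are bounded in $H^1(X)$. A weak limit is admissible, because a subsequence converges almost everywhere. Finally, $J$ is weakly lower semicontinuous.
\end{proof}

\begin{lemma}\label{lem:minimizer}
Let $V$ minimize $J$. Then $V$ is stationary and locally Lipschitz in conformal charts, and $\bar V>0$ almost everywhere. It equals $v_D$, where the configuration $D$ consists of $\{V>0\}$ and the sources. The differential $Q=\sum_i(\partial_zV_i)^2\mathrm{d}z^2$ has the properties stated in Theorem~\ref{thm:energy}(1).
\end{lemma}

\begin{proof}
Work over a disc. At a boundary point the even extension of $V$ is still a local minimizer, because each half of a competitor is a competitor.

Let $\varphi\ge0$ be a test function and $t>0$. Replacing $V_i$ by $(V_i-t\varphi)^+$ gives $\int|\nabla V_i|^2\le\int|\nabla(V_i-t\varphi)|^2$, so $\Delta V_i\ge0$. Next, replace $V_i$ by $(\hat V_i+t\varphi)^+$ and every other $V_j$ by $(V_j-t\varphi)^+$. The result is segregated, and $\hat V_i$ becomes $\hat V_i+t\varphi$. By~\eqref{eq:grad}, $\Delta\hat V_i\le0$.

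Composing all the $V_i$ with the flow of a compactly supported vector field also gives competitors. The vanishing of the first variation says that $\partial_{\bar z}Q=0$ in distributions. By Weyl's lemma, $Q$ is holomorphic on $\So$. Since $|\nabla\bar V|=2|Q|^{1/2}$, the functions $V$ and $\bar V$ are locally Lipschitz. On the open set $\{V>0\}$ we have $\hat V=V$, so $V$ is harmonic there.

On $\{0<|z|<2\}\subset B_\ell$, the function $\hat V-S$ is superharmonic and has finite energy. It is therefore superharmonic across the centre, and bounded below near it. So $V>0$ near the source, and $V-S$ extends harmonically. In particular $Q$ has a double pole at $u_\ell$. Since $Q$ vanishes almost everywhere on $\{\bar V=0\}$, this set has zero area. It is not polar, since otherwise $\bar V$ would be harmonic on $\So$ with total flux $1$. Thus $D$ is a configuration, and $V=v_D$ by the maximum principle.

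Finally, take a coordinate $z=x+iy$ in which $Q=\mathrm{d}z^2$. Then $\partial_zV_i\in\{0,\pm1\}$ almost everywhere, so $\bar V$ depends only on $x$. It is convex with slopes $\pm2$. Locally it therefore vanishes on one vertical line or nowhere.
\end{proof}

\begin{lemma}\label{lem:energy}
There is a constant $C$ such that $J(v_D)=C-\frac1\pi\LE_{\bs\gamma}(p(D);\bs u)$ for every configuration $D$.
\end{lemma}

\begin{proof}
Changing $S$ by a smooth function with compact support in $X$ changes $J$ by a constant, by integration by parts. To compare two configurations, we may therefore assume that $S$ is supported in both.

Then $w=v_D-S$ has zero boundary values in $D$ and satisfies $-\Delta w=\Delta S$. Hence $J(v_D)=-\int w\Delta S=\int S\Delta S-\int v_D\Delta S$. By the symmetry of Green's function,
\[
\int v_D\Delta S=\sum_\ell\gamma_\ell w(\tilde u_\ell)=\frac1{2\pi}\sum_\ell\gamma_\ell\Big(\gamma_\ell\log\CR(p(D);u_\ell)+\sum_{k\ne\ell}\gamma_k\Green(p(D);u_k,u_\ell)\Big).
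\]
By~\eqref{eq:energy}, this is $\frac1\pi\LE_{\bs\gamma}(p(D);\bs u)$.
\end{proof}

Under~\eqref{eq:H}, these three lemmas show that $\LM$ is the set of functions $\one\{V>0\}$ with $V$ a minimizer of $J$. They prove Theorem~\ref{thm:energy}(1).

\subsection{Lyapunov function and proof of Theorem~\ref{thm:flow}(3)}\label{subsec:lyapunov}

\begin{lemma}\label{lem:lyapunov}
Let $V$ be stationary and let $(\chi,v)$ be a weak solution. Then, for every $t$ in its time interval,
\[
\int_0^t\|\nabla d(v_s,V)\|_2^2\ud s\le\int_X(\chi_t-\chi_0)V\ud A\le\int_XV\ud A .
\]
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_n$ and $d=d(v,V)$. Since $\hat v=v$ on $\{v>0\}$, we have $\la\hat v,\zeta v\ra=\la v,\zeta v\ra\le0$. In the same way $\la\hat V,\zeta V\ra\le0$. Since $\Delta\hat V\le0$, we have $\la\hat V,\zeta v\ra\ge0$. These three inequalities give
\[
-\la\hat v,\zeta V\ra\ge\la\hat v-\hat V,\zeta(v-V)\ra=\int_\Sigma\nabla d\cdot\nabla(\zeta d).
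\]

The last identity holds fibre by fibre. If $v$ and $V$ are carried by one sheet $k$, only that sheet contributes, and $\hat v_k-\hat V_k=v_k-V_k=\pm d$. If $v$ is on sheet $j$ and $V$ is on sheet $k\ne j$, then $\hat v_j-\hat V_j=d$ and $\hat v_k-\hat V_k=-d$. The two contributions add up to $\nabla d\cdot\nabla(\zeta v_j+\zeta V_k)$.

Now use $\zeta V$ as a test function in~\eqref{eq:weak}, and let $n\to\infty$ with the help of~\eqref{eq:hardy}.
\end{proof}

The next lemma proves Theorem~\ref{thm:flow}(3). It does not require $\chi_0$ to be a colouring.

\begin{lemma}\label{lem:global}
Assume~\eqref{eq:H}. A weak solution on $[0,T)$ with $0<T<\infty$ cannot tend to a degenerate colouring as $t\uparrow T$.
\end{lemma}

\begin{proof}
Suppose that $\chi_t$ tends to the indicator of a one-sheeted component $X_1$, of weight $a<1/2$. By (W1), the area $Z(t)=|\Sigma|-\int_{X_1}\chi_t\ud A$ is $O(T-t)$. Let $0\le\varphi\le1$ be a sum of radial bump functions, one on each $B_\ell\not\subset X_1$, each equal to $1$ near its source. Then $R(t)=\int\chi_t\varphi\ud A$ satisfies $0\le R\le Z$.

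Write $v=v_1+v'$, where $v_1$ is the part of $v$ on $X_1$. On the support of $\varphi$ we have $\hat v=\widehat{v'}-v_1$. Test the subharmonicity of $v_1$ with $\zeta_n(1-\bar\varphi)$. With~\eqref{eq:flux}, this gives
\[
\int_\Sigma\nabla v_1\cdot\nabla(\zeta_n\bar\varphi)\ge\int_\Sigma\nabla v_1\cdot\nabla\zeta_n\to-a .
\]
Again by~\eqref{eq:flux}, $-\la\widehat{v'},\zeta_n\varphi\ra\to1-a-\la\widehat{v'},\varphi\ra$.

Let $V$ be a minimizer of $J$. The set $\{\overline{v'}>0\}$ has area at most $Z$. So Cauchy--Schwarz and~\eqref{eq:triangle} give $|\la\widehat{v'},\varphi\ra|\le CZ^{1/2}(1+\|\nabla d(v,V)\|_2)$. Testing~\eqref{eq:weak} with $\zeta_n\varphi$, we obtain
\[
0\ge R(T-)-R(T-s)\ge(1-2a)s-Cs^{1/2}\int_{T-s}^T\big(1+\|\nabla d(v_t,V)\|_2\big)\ud t .
\]
By Lemma~\ref{lem:lyapunov}, the last integral is $o(s^{1/2})$. This is a contradiction for small $s$.
\end{proof}

\subsection{Rigidity and proof of Theorem~\ref{thm:energy}}\label{subsec:convergence}

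\begin{lemma}\label{lem:rigidity}
Let $V$ minimize $J$. Let $v$ be segregated and subharmonic, with finite energy over compact subsets of $\So$. Suppose that $d(v,V)$ is a constant $c>0$. Then the following hold.
\begin{enumerate}
\item[(1)] Near each point of $\{\bar V=0\}$, one of the functions $\hat V_k$ is harmonic.
\item[(2)] There are signs with $\sum_\ell\pm\gamma_\ell=0$ such that $\{\bar V=0\}$ is a level set of $\sum_\ell\pm\gamma_\ell\Green_\Sigma(u_\ell,\cdot)$.
\item[(3)] The function $v$ is admissible and minimizes $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:triangle}, $|\nabla\bar v|=|\nabla\bar V|$, so $v$ and $\bar v$ are continuous. Where $V_k>0$, we have $c=|\hat v_k-V_k|$. Write $\hat v_k=V_k+\varsigma c$ there. The sign $\varsigma$ is locally constant on $\{\bar V>0\}$. Define $h=\varsigma\bar V$ on this set and $h=0$ elsewhere. Then $h$ is harmonic on $\{\bar V>0\}$.

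Suppose that $\bar V(x)=0$. Then $v_k(x)=c$ on some sheet $k$, and near $x$ we have $v_k>\bar V$. So $\hat V_k=v_k-c$ near $x$. The left side is superharmonic and the right side is subharmonic, which proves~(1). Near $x$, the sign $\varsigma$ is positive exactly where $V_k>0$, so $h=\hat V_k$.

Thus $h$ is harmonic on $\So$. Near $u_\ell$ it equals $\varsigma_\ell S+O(1)$ for a sign $\varsigma_\ell$. Its total flux vanishes, so $\sum_\ell\varsigma_\ell\gamma_\ell=0$, and~(2) follows.

Near the $\ell$-th source we have $v-V=\varsigma_\ell c$, so $v$ is admissible. Since $|\nabla\bar v|=|\nabla\bar V|$, integration by parts gives
\[
J(v)-J(V)=-2\int\nabla S\cdot\nabla(v-V)-2\int(v-V)\Delta S=-2c\sum_\ell\varsigma_\ell\gamma_\ell=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:compact}
Assume~\eqref{eq:H}, and let $V$ minimize $J$. Let $v^n$ be admissible and subharmonic, with $\|\nabla d(v^n,V)\|_2\to0$. Then a subsequence of $v^n$ converges almost everywhere to a minimizer of $J$.
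\end{lemma}

\begin{proof}
Let $c_n$ be the mean of $d_n=d(v^n,V)$, so that $d_n-c_n\to0$ in $H^1(\Sigma)$. By~\eqref{eq:triangle}, the energy of $v^n$ over each compact subset of $\So$ is bounded.

Suppose that $c_n\to\infty$ along a subsequence. Then $\bar v^n\to\infty$ in measure. Lemma~\ref{lem:poincare} bounds $v^n$ in $L^1$, over compact sets, on every component that is not large. After a further extraction, there is thus a one-sheeted component $X_1$ on which $v_1^n\to\infty$ in measure. On $\{v_1^n>V_1\}$ we have $d_n=v_1^n-\hat V_1$. Hence $\nabla v_1^n\to\nabla\hat V_1$ in measure, and so in $L^1_{\mathrm{loc}}$. Then $\hat V_1$ is subharmonic as well as superharmonic on $\So$. By~\eqref{eq:flux}, the weight $a$ of $X_1$ satisfies $a=1-a$. This contradicts~\eqref{eq:H}.

We may therefore assume that $c_n\to c<\infty$. By Rellich's theorem, we may also assume that $v^n\to v$ and $\bar v^n\to q$ almost everywhere and weakly in $H^1_{\mathrm{loc}}$. The limit $v$ is segregated and subharmonic. As in Step~2 of Proposition~\ref{prop:limitpoints}, the function $e=q-\bar v$ is nonnegative and subharmonic.

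Where $V_k>0$, we have $d_n=\bar v^n+\bar V-2\min(v_k^n,V_k)$. In the limit, $c=d(v,V)+e$. So $e$ is bounded, and it is constant by the Liouville property. It vanishes where $\bar v>0$, because there $v^n$ is eventually carried by a fixed sheet. This set contains $\{\bar V>c\}$, which has positive area. Hence $e=0$ and $d(v,V)=c$. If $c=0$, then $v=V$. Otherwise Lemma~\ref{lem:rigidity} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Part~(1) was proved in Section~\ref{subsec:max}. Fix a minimizer $V$ of $J$.

For~(2), let $V'$ be another minimizer. It defines a time-independent weak solution, so $d(V',V)$ is constant by Lemma~\ref{lem:lyapunov}. Now apply Lemma~\ref{lem:rigidity}(2).

For~(3), Lemma~\ref{lem:lyapunov} gives times $t_n$ with $\|\nabla d(v_{t_n},V)\|_2\to0$. We choose them outside the null sets of times in (W2) and (W3). By Lemma~\ref{lem:compact}, a subsequence of $v_{t_n}$ converges almost everywhere to a minimizer $V'$. Put $\chi^*=\one\{V'>0\}\in\LM$. Since $\chi_{t_n}=1$ on $\{v_{t_n}>0\}$, we have $\int\chi_{t_n}\chi^*\ud A\to|\Sigma|$. By Proposition~\ref{prop:overlap}, $\int\chi_t\chi^*\ud A$ increases to $|\Sigma|$. This is convergence in $L^1$.

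The bound in Lemma~\ref{lem:lyapunov} does not depend on the solution. So the same argument applies to a sequence of weak solutions, with a time $t_n\le n$ chosen for the $n$-th one. It shows, by contradiction, that for every $\eps>0$ there is $T$ such that every weak solution on $[0,\infty)$ satisfies
\begin{equation}\label{eq:uniform}
\int\chi_T\chi^*\ud A>|\Sigma|-\eps\qquad\text{for some }\chi^*\in\LM.
\end{equation}

For~(4), the Markov property reduces the claim to time $T$, with arbitrary initial states and an arbitrary phase of the firing order. Let $\eps$ be small. If the initial state covers an area larger than $|\Sigma|-\eps/2$ of a one-sheeted component, move $\lfloor\eps\delta^{-2}\rfloor$ interior sites to another component. By Lemma~\ref{lem:coupling}, this changes $\chi_T^\delta$ by at most $2\eps$ in $L^1$.

Apply Proposition~\ref{prop:limitpoints} to the modified chains. Every limit point has $T(\chi)>0$, and then $T(\chi)=\infty$ by Lemma~\ref{lem:global}. So every limit point satisfies~\eqref{eq:uniform}. For the original chains this gives $\limsup\dist_{L^1}(\chi_T^\delta,\LM)\le4\eps$, almost surely along the subsequence. Since $\eps$ and the sequence were arbitrary, \eqref{eq:relax} follows.
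\end{proof}

\subsection{Proof of Propositions~\ref{prop:strebel} and~\ref{prop:two}}\label{subsec:consequences}

\begin{proof}[Proof of Proposition~\ref{prop:strebel}]
The surface $\So\cup\{u_\ell\}$ is not simply connected. So air is the only one-sheeted component, and~\eqref{eq:H} holds. Lift each $D_\ell$ through $\tilde u_\ell$, and let $V$ be the pressure of the resulting configuration.

We claim that the sectors meeting at a point $x$ of the critical graph lie on distinct sheets. Suppose that two of them lie on one sheet, necessarily in some $X_\ell$. Join $u_\ell$ to $x$ through these sectors by two disjoint arcs in $D_\ell$. The resulting simple loop lifts to a closed loop. It is therefore contractible in $\So\cup\{u_\ell\}$, and bounds a disc with no marked point in its interior.

The loop meets the graph only at $x$, and there are edges at $x$ on both of its sides. In the part of the graph inside the disc, every vertex other than $x$ has degree at least three. So that part contains a cycle. The cycle encloses a face, and hence a marked point. This contradiction proves the claim.

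Near an interior point of an edge, in a suitable natural coordinate, $V$ equals $(\operatorname{Re}z)^+$ on one sheet and $(\operatorname{Re}z)^-$ on another. Then $\hat V$ equals $\pm\operatorname{Re}z$ on these two sheets and $-|\operatorname{Re}z|$ on the others. The vertices have zero capacity, so $V$ is stationary.

By Lemma~\ref{lem:lyapunov}, the distance $d$ between $V$ and any minimizer of $J$ is constant. By Lemma~\ref{lem:rigidity}(3), $V$ is itself a minimizer. If there were a second one, Lemma~\ref{lem:rigidity}(1) would make some $\hat V_k$ harmonic near a vertex. But the vertex has at least three sectors, on distinct sheets. So some edge has neither side on sheet $k$, and near that edge $\hat V_k=-|\operatorname{Re}z|$ is not harmonic. Thus $\LM=\{\one\{V>0\}\}$. The remaining statements follow from Theorems~\ref{thm:flow} and~\ref{thm:energy}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
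Label blue by $1$ and red by $2$. The palette is finite, so all limit points of the chain satisfy $\chi_1+\chi_2=1$. Test~\eqref{eq:weak} with $\zeta_n$ on either copy and use~\eqref{eq:flux}. This shows that neither area decreases. Both areas are therefore constant, and the solution never degenerates. On the lattice, each period of the firing order preserves the number of blue sites.

For every $c$, the function $V^c=\frac1{2\pi}((h-c)^+,(h-c)^-)$ is stationary, and $d(v,V^0)=|v_1-v_2-h/2\pi|$. Consider a sequence of time slices $(\chi^n,v^n)$ of weak solutions of blue area $\alpha$, with $\|\nabla d(v^n,V^0)\|_2\to0$. There are constants $c_n$ such that $2\pi(v_1^n-v_2^n)-(h-c_n)\to0$ in $L^2$. Along a subsequence, $c_n\to c\in[-\infty,\infty]$. The level sets of $h$ have zero area, so $\chi_1^n\to\one\{h>c\}$ in $L^1$. The constraint on the area forces this limit to be $\chi^{(\alpha)}$.

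This statement replaces Lemma~\ref{lem:compact}. The proofs of Theorem~\ref{thm:energy}(3) and~(4) now apply, with no need to modify the initial state.
\end{proof}

\begin{remark}\label{rem:gff}
Let $\Omega$ be the unit disc, now with the Dirichlet condition, and let $h=\sum_\ell\gamma_\ell\Green(\Omega;u_\ell,\cdot)$ with real weights. The zero set of $h$ is a two-colour interface as in Proposition~\ref{prop:two}: reflect $h$ oddly to the sphere and colour each source by its sign. Let $\PP_{\beta\bs\gamma}$ be the law of the level lines $\bs\eta$ of the GFF with alternating boundary data plus $\beta h$. By~\cite[Theorem~1.1]{LLW}, its density with respect to $\PP_{\bs0}$ is at most
\[
\exp\Big(-\beta^2\big(\LE_{\bs\gamma}(\Omega;\bs u)-\LE_{\bs\gamma}(\Omega\setminus\bs\eta;\bs u)\big)+\pi\beta\sum_\ell|\gamma_\ell|\Big).
\]

Let $f=h-\sum_\ell\gamma_\ell\Green(\Omega\setminus\bs\eta;u_\ell,\cdot)$. This function equals $h$ on $\bs\eta\cup\partial\Omega$ and is harmonic elsewhere. The difference of the energies is $\frac12\sum_\ell\gamma_\ell f(u_\ell)=\frac1{4\pi}\int|\nabla f|^2$. If $\bs\eta$ meets $\{|h|\ge\eps\}$, it contains an arc of diameter at least $r(\eps)>0$ on which $|f|\ge\eps/2$. The capacity of such an arc is bounded below, so $\int|\nabla f|^2\ge c(\eps)>0$.

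Hence $\PP_{\beta\bs\gamma}[\bs\eta\not\subset\{|h|<\eps\}]\le e^{-c'(\eps)\beta^2}$ for large $\beta$. The level lines with large singularities thus concentrate on the equilibrium interface of the two-colour flow.
\end{remark}

\end{document}
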